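\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\ch}{ch}

\title{K-theory, cubic manifolds and Hartshorne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove Hartshorne's complete intersection conjecture for non-singular
  complex varieties cut out by cubics, in all sufficiently large dimensions and
  uniformly in the codimension. At most finitely many families of such varieties
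  can therefore violate it. The proof rests on a numerical form of the
  conjecture, obtained from topological K-theory: for $n$ large, a non-singular
  $n$-fold of codimension at most $(1-\epsilon)n$ cut out by equations of degree
  at most $n^{\epsilon/10}$ has the Chern numbers and Hilbert polynomial of a
  complete intersection.
\end{abstract}

\section{Introduction}\label{intro}
  Hartshorne's conjecture \cite{Hartshorne} predicts that a non-singular variety
  $X \subset \PP^N$ of dimension $n$ and codimension $c$ is a complete
  intersection as soon as $n \ge 2c+1$. Most results in arbitrary codimension
  assume that the degree of $X$, or the number of its equations, is small
  compared with $N$. An important exception is the theorem of Ionescu and Russo
  \cite{IR}, who proved the conjecture in its full range for varieties cut out by
  quadrics. The next case, that of cubics, has remained open.

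  We settle this case in all sufficiently large dimensions
  (theorem \ref{main}):
  \begin{quote}
    \emph{There is an absolute constant $n_0$ such that every non-singular complex
    variety with $n \ge 2c+1$ and $n \ge n_0$ which is cut out
    scheme-theoretically by equations of degree at most three is a complete
    intersection.}
  \end{quote}
  Nothing is assumed about the number of equations, and the degree of $X$ may be
  exponentially large in $N$. The constant $n_0$ is effective but very large. We
  do not treat the dimensions below it, which contain finitely many families.

  The main step applies to equations of higher degree, and to codimensions well
  beyond Hartshorne's range. If $c \le (1-\epsilon)n$, if $X$ is cut out in degree
  at most $n^{\epsilon/10}$ and if $n$ is large, we show that the normal bundle of
  $X$ is numerically a sum of line bundles (proposition \ref{key}). In
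  particular the degree, Chern numbers and Hilbert polynomial of $X$ are those of
  a complete intersection (corollary \ref{numerical}).

  The method is to play the size of the Chern classes of the normal bundle
  against the integrality of its class in K-theory. By the Barth-Larsen theorem
  there is a highly connected map $\PP^k \to X$, where $k$ is about $(n-c)/2$.
  The equations of $X$ bound the Chern roots of the normal bundle on $\PP^k$, and
  an element of $K(\PP^k)$ with small Chern roots is an integral combination of a
  few line bundles. On $X$ the normal bundle differs from this combination by an
  element of high filtration. Adams' integrality theorem then shows that the Chern
  character of the difference is too small to be non-zero on any cycle of
  moderate degree.

  For cubics we pass from numbers to geometry by studying the map which the
  equations define on the projectivized normal bundle. The Chern classes bound
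  its fibres from above, while a line on which the normal bundle had the wrong
  splitting type would bound them from below. The two bounds conflict when
  $n \ge 2c+1$.

\section{Manifolds of small codimension}\label{small}
  We work over $\C$. Throughout, $X \subset \PP^N$ is a non-singular irreducible
  projective variety of dimension $n$ and codimension $c \ge 1$, with ideal sheaf
  $\cI$, normal bundle $\cN$ and hyperplane class $h$. Degrees of cycles on $X$ are
  taken with respect to $h$, and $K(X)$ denotes topological complex K-theory.

  \begin{definition}
    Let $d \ge 2$. We say $X$ is defined in degree $d$ if $\cI(d)$ is globally
    generated, i.e., if $X$ is the scheme-theoretic intersection of hypersurfaces
    of degree at most $d$.
  \end{definition}

  In this case $X$ is a component of the intersection of $c$ general hypersurfaces
  of degree $d$ containing it, so $\deg X \le d^c$. We put:
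  \begin{align*}
    E = \cN(-1), \qquad a = d-1
  \end{align*}
  The bundle $E$ is a quotient of $\cO^{N+1}$ by the Euler sequence, and
  $E^*(a) = \cN^*(d)$ is globally generated. We normalize Segre classes by
  $s(E) = c(E^*)^{-1}$.

  \begin{lemma}\label{bounds}
    Let $X$ be defined in degree $d$, let $V$ be an effective cycle of dimension
    $v$ on $X$ and let $0 \le j \le v$. Then $c_j(E)\cap V$ and $s_j(E)\cap V$ are
    represented by effective cycles (possibly zero), and:
    \begin{align*}
      \deg (c_j(E)\cap V) &\le \binom{c}{j}a^j\deg V\\
      \deg (s_j(E)\cap V) &\le \binom{c-1+j}{j}a^j\deg V \le 2^{c+j}a^j\deg V
    \end{align*}
  \end{lemma}
  \begin{proof}[Proof:]
    We may assume $V$ is an irreducible subvariety. Let
    $\Theta_V \subset V\times\PP^N$ be the variety of pairs $(x,z)$ such that $z$
    lies in the embedded tangent space of $X$ at $x$, and let $\zeta$ be the
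    hyperplane class of the second factor. Then $\Theta_V$ is the zero scheme of
    the regular section $\cO(-\zeta) \to \cO^{N+1} \to E$, so its class is
    $\sum_i c_i(E)\zeta^{c-i}$. Hence $c_j(E)\cap V$ is the push-forward of
    $\zeta^{N-c+j}\cap\Theta_V$, which is effective.

    Since $E^*(a)$ is globally generated, $\Theta_V$ is the base locus of a linear
    system of divisors of class $ah+\zeta$. As it has codimension $c$, a general
    choice of $c$ of these divisors meets properly, and so
    $(ah+\zeta)^c - [\Theta_V]$ is effective. Intersecting with
    $h^{v-j}\zeta^{N-c+j}$ gives the first inequality.

    Next let $\Phi \to V$ be the bundle of lines in $E^*|_V$, with tautological
    subbundle $\cO(-\eta)$. The class $\eta$ is base-point free, and
    $s_j(E)\cap V$ is the push-forward of the effective class
    $\eta^{c-1+j}\cap\Phi$. Choose $c$ sections of $E^*(a)$ which form a basis at a
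    general point of $V$. They give a map $\cO(-ah-\eta') \to E^*$ on
    $V\times\PP^{c-1}$, where $\eta'$ is the hyperplane class of $\PP^{c-1}$, and
    hence a birational map from $V\times\PP^{c-1}$ to $\Phi$. On its graph
    $ah+\eta'-\eta$ is effective, while $h$, $\eta$, $\eta'$ are nef. Therefore:
    \begin{align*}
      \eta^{c-1+j}h^{v-j} \le (ah+\eta')^{c-1+j}h^{v-j}
        = \binom{c-1+j}{j}a^j\deg V
    \end{align*}
    which is the second inequality.
  \end{proof}

  These bounds grow only exponentially with $j$, whereas the Chern character
  divides by $j!$. The next proposition exploits the difference. We write $e_j$ for
  the elementary symmetric functions.

  \begin{proposition}\label{key}
    For every $0<\epsilon<1$ there is a number $n(\epsilon)$ with the following
    property. Suppose that $X$ is defined in degree $d$ and that:
    \begin{align*}
      n \ge n(\epsilon), \qquad c \le (1-\epsilon)n, \qquad d \le n^{\epsilon/10}
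    \end{align*}
    Then there are integers $d_1,\ldots,d_c$ with $1 \le d_i \le d$ such that:
    \begin{align}\label{split}
      c_j(\cN)\cdot V = e_j(d_1,\ldots,d_c)\deg V
    \end{align}
    for every $j$ and every effective $j$-dimensional cycle $V$ on $X$ of degree at
    most $D = n^{\epsilon n/4}$.
  \end{proposition}

  Linear sections of $X$ are among the cycles allowed, since $d^c \le D$. Also,
  cutting a cycle by a general hyperplane does not change its degree. Thus
  \eqref{split} is equivalent to the corresponding statement for any twist of
  $\cN$ or $\cN^*$.

  \begin{proof}[Proof:]
    We take $n$ large in terms of $\epsilon$ alone, and put
    $k = \lfloor (n-c)/2\rfloor$. Thus $k \ge (\epsilon n-1)/2 \ge \epsilon n/3$.

    The Barth-Larsen theorem (\cite{Barth, Larsen}; see \cite{PAG} \S 3.2) states
    that $\pi_i(\PP^N,X) = 0$ for $i \le n-c+1$. It follows that
    $H^{2j}(X,\Z) = \Z h^j$ for $j \le k$, and that a linear embedding
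    $\PP^k \to \PP^N$ is homotopic to a continuous map:
    \begin{align*}
      g : \PP^k \to X
    \end{align*}
    This map induces isomorphisms on $\pi_i$ for $i \le 2k$, and
    $g^*\cO(1) \simeq \cO(1)$ topologically.

    \medskip\noindent\emph{Step 1: the class of $g^*E$.}
    For $j \le k$ write $c_j(E) = \gamma_jh^j$ and $s_j(E) = \sigma_jh^j$, and set:
    \begin{align*}
      C(u) = \sum_{j=0}^k \gamma_ju^j, \qquad S(u) = \sum_{j=0}^k \sigma_j(-u)^j
    \end{align*}
    Then $CS \equiv 1 \bmod u^{k+1}$. By lemma \ref{bounds} with $V = X$, the
    coefficient of $u^j$ in $CS$ has absolute value at most:
    \begin{align}\label{convolution}
      \sum_i \binom{c}{i}a^i\cdot 2^{c+j-i}a^{j-i} \le 4^c(2a)^j
    \end{align}
    Let $L = 4^{\lceil 3/\epsilon\rceil}$ and $R = 2aL$. Since $L^k \ge 4^n$, for
    $|u| \le 1/R$ we have:
    \begin{align*}
      |C(u)S(u)-1| \le 4^c\sum_{j>k}L^{-j} \le 4^cL^{-k} < 1
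    \end{align*}
    So $C$ has no zero in this disc, and $C(u) = \prod_{i=1}^k(1+x_iu)$ for complex
    numbers $x_i$ (some perhaps zero) with $|x_i| < R$. As $C(h)$ is the total Chern
    class of $g^*E$, we obtain:
    \begin{align*}
      \ch(g^*E + k - c) = \sum_{i=1}^k e^{x_ih}
    \end{align*}
    For $n$ large we have $R \le \sqrt k$. The K-theory of projective space allows
    very few elements of this form: they are described by proposition
    \ref{projective} in appendix \ref{appendix}. After absorbing $c-k$ in the
    coefficient of $\cO$, that proposition gives integers $m_l$ with
    $|m_l| \le 2^n$ such that the element:
    \begin{align*}
      \alpha = E - \sum_{|l|<2R} m_l\,\cO(l) \in K(X)
    \end{align*}
    satisfies $g^*\alpha = 0$.

    \medskip\noindent\emph{Step 2: the Chern character in all degrees.}
    Let $p_j = j!\ch_j(E)$ and $t_j = \sum_l m_l\,l^j$. We claim that for
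    $1 \le j \le n$ and every effective $j$-dimensional cycle $W$:
    \begin{align}\label{power_sums}
      p_j\cdot W = t_j\deg W \mbox{\quad provided $\deg W \le (2d)^nD$}
    \end{align}
    This says that $\ch_j(\alpha)\cdot W = 0$. By proposition \ref{adams} we have
    $\ch_j(\alpha) = 0$ for $j \le k$, so assume $j > k$.

    The identity $p_j = \sum_{i=1}^j(-1)^{i-1}i\,c_i(E)s_{j-i}(E)$, together with
    lemma \ref{bounds} and \eqref{convolution}, gives
    $|p_j\cdot W| \le j\,4^c(2a)^j\deg W$. We also have
    $|t_j| \le 4R\cdot 2^n(2R)^n$. Hence there is a constant $A$, depending only on
    $\epsilon$, such that:
    \begin{align*}
      |\ch_j(\alpha)\cdot W| \le \frac{(Ad)^n}{j!}\deg W
    \end{align*}
    On the other hand proposition \ref{adams} gives a positive integer
    $\mu(j-k) \le \kappa^n(j-k)!$, with $\kappa$ an absolute constant, such that
    $\mu(j-k)\ch_j(\alpha)\cdot W$ is an integer. Since $(j-k)!/j! \le 1/k!$, the
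    absolute value of this integer is at most:
    \begin{align*}
      \frac{(2\kappa A)^nd^{2n}D}{k!} \le \frac{(2\kappa A)^n\,n^{9\epsilon n/20}}{k!}
    \end{align*}
    But $\log k! \ge \frac{\epsilon}{2}n\log n - O(n)$, so the right-hand side is
    less than $1$ for $n$ large. This proves \eqref{power_sums}.

    \medskip\noindent\emph{Step 3: the Chern classes.}
    Expand at $u=0$ the rational function:
    \begin{align*}
      Q(u) = \prod_{|l|<2R}(1+lu)^{m_l} = \sum_{j\ge 0}q_ju^j
    \end{align*}
    We show by induction on $j$ that $c_j(E)\cdot V = q_j\deg V$ for every
    effective $j$-dimensional cycle $V$ of degree at most $D$. The case $j=0$ is
    clear. For $1 \le i \le j$, lemma \ref{bounds} represents $c_{j-i}(E)\cap V$ by
    an effective $i$-dimensional cycle $W_i$ of degree at most $(2d)^nD$. The
    inductive hypothesis, applied to a linear section of $V$, shows that
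    $\deg W_i = q_{j-i}\deg V$. Newton's identities and \eqref{power_sums} now give:
    \begin{align*}
      j\,c_j(E)\cdot V = \sum_{i=1}^j(-1)^{i-1}p_i\cdot W_i
        = \sum_{i=1}^j(-1)^{i-1}t_iq_{j-i}\deg V = j\,q_j\deg V
    \end{align*}

    \medskip\noindent\emph{Step 4: $Q$ is a polynomial.}
    Take for $V$ the linear sections of $X$. Since $E$ has rank $c$, we find that
    $q_j = 0$ for $c < j \le n$. Thus $Q \equiv Q_0 \bmod u^{n+1}$ for a polynomial
    $Q_0$ of degree at most $c$. Put $\Delta = \prod_{|l|<2R}(1+lu)$. Both $\Delta$
    and $\Delta Q'/Q$ are polynomials of degree less than $4R$. Therefore:
    \begin{align*}
      \Delta Q_0' - (\Delta Q'/Q)\,Q_0
    \end{align*}
    is a polynomial of degree less than $c+4R$ which is divisible by $u^n$. For $n$
    large $c+4R \le n$, so it vanishes and $Q = Q_0$.

    Consequently $Q(u) = \prod_{i=1}^c(1+l_iu)$ for some integers $l_i$, possibly
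    zero. The Chern classes of the globally generated bundles $E$ and $E^*(a)$ have
    non-negative degrees. So the polynomials $\prod(1+l_iu)$ and
    $\prod(1+(a-l_i)u)$ have non-negative coefficients, and hence no positive real
    zeros. This means that $0 \le l_i \le a$, and we take $d_i = l_i+1$.
  \end{proof}

  \begin{corollary}\label{numerical}
    Under the hypotheses of proposition \ref{key}, and after increasing
    $n(\epsilon)$ if necessary, $X$ has the same degree, Chern numbers and Hilbert
    polynomial as a non-singular complete intersection of type $(d_1,\ldots,d_c)$
    in $\PP^N$.
  \end{corollary}
  \begin{proof}[Proof:]
    The self-intersection formula $c_c(\cN) = (\deg X)h^c$ gives
    $\deg X = d_1\cdots d_c$. By the normal bundle sequence and Riemann-Roch it is
    now enough to show that, in any monomial of total degree $n$ in $h$ and the
    $c_j(E)$, each $c_j(E)$ may be replaced by $q_jh^j$.

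    For $j \le k$ these two classes are equal. There remain at most
    $n/k \le 3/\epsilon$ factors with $j>k$. Applying them to $X$ one at a time we
    obtain, by lemma \ref{bounds}, effective cycles of degree at most
    $2^{3c/\epsilon}d^{n+c}$, which is less than $D$ for $n$ large. So each
    application of a class $c_j(E)$ multiplies the degree by $q_j$.
  \end{proof}

  \begin{remark}
    The Barth-Larsen theorem and the self-intersection formula show that every
    $c_j(\cN)$ is a multiple of $h^j$ when $n \ge 3c-2$; see \cite{Fedorov} for a
    recent application. In Hartshorne's range they can miss about half of the Chern
    classes, and these are recovered by Step 2. Note also that one cannot take
    $\epsilon = 0$, even with $d=2$: the Segre variety
    $\PP^1\times\PP^{n-1} \subset \PP^{2n-1}$ is cut out by quadrics, but its degree
    $n$ need not be a power of two.
  \end{remark}

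\section{Cubic manifolds}\label{cubic}
  We now turn the numerical splitting of $\cN$ into an actual one. This order of
  argument is familiar from the work of Ancona, Peternell and Wi\'sniewski
  \cite{APW} on Fano bundles of rank two.

  \begin{definition}
    A cubic manifold is a non-singular irreducible projective variety defined in
    degree $3$.
  \end{definition}

  In the three lemmas below $X$ is a non-degenerate cubic manifold with
  $n \ge 2c+1$, or equivalently:
  \begin{align}\label{range}
    N \ge 3c+1
  \end{align}
  We assume $n \ge n_0$, where $n_0$ is the larger of $n(1/2)$ and $2^{72}$. Then
  proposition \ref{key} applies with $\epsilon = 1/2$ and $d=3$, and moreover:
  \begin{align}\label{room}
    64^N \le 512^n \le n^{n/8} = D
  \end{align}

  \begin{lemma}\label{quotient}
    For some $0 \le r \le c$ there is an exact sequence of vector bundles:
    \begin{align}\label{sequence}
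      0 \to \cO^{c-r} \to \cN^*(3) \to G \to 0
    \end{align}
    such that $c_j(G)\cdot V = \binom{r}{j}\deg V$ for every effective
    $j$-dimensional cycle $V$ of degree at most $D$.
  \end{lemma}
  \begin{proof}[Proof:]
    The integers $d_i$ of proposition \ref{key} lie in $\{1,2,3\}$. Suppose one of
    them is $1$. Then $c_c(E)\cdot h^{n-c} = 0$. In the notation of lemma
    \ref{bounds} this says that $\zeta^Nh^{n-c}\cdot\Theta_X = 0$, so
    $\Theta_X \to \PP^N$ is not surjective. Its image is the tangent variety of $X$.
    A tangent variety of dimension less than $2n$ coincides with the secant variety
    \cite{FH}. But Zak's theorem on linear normality \cite{Zak} says that the secant
    variety is all of $\PP^N$ whenever $3n > 2(N-2)$, and we have a contradiction.

    So $r$ of the $d_i$ equal $2$, say, and the others equal $3$. Hence
    $c_j(\cN^*(3))\cdot V = \binom{r}{j}\deg V$ for the cycles in question. The bundle
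    $\cN^*(3)$ is globally generated. If $r<c$, the locus where $c-r$ general
    sections are dependent is therefore empty or of pure codimension $r+1$, and it
    represents $c_{r+1}(\cN^*(3))$ (see \cite{Fulton} chapter 14). This class has
    degree zero, so the locus is empty.
  \end{proof}

  Suppose for the next two lemmas that $r \ge 1$. The cubics containing $X$ embed
  the blow-up of $\PP^N$ along $X$ in a product $\PP^N\times\PP^M$. Let $\Xi$ be the
  exceptional divisor and let $\xi = 3h-\Xi$ be the hyperplane class of $\PP^M$.
  Then $\Xi$ is the bundle of one-dimensional quotients of $\cN^*(3)$, with
  tautological class $\xi$. It contains the bundle $P$ of one-dimensional quotients
  of $G$. Thus:
  \begin{align*}
    P \subset X\times\PP^M, \qquad \dim P = n+r-1
  \end{align*}
  We write $\phi : P \to \PP^M$ for the second projection.

  \begin{lemma}\label{semismall}
    The set $\Gamma = \{(y,y') \in P\times P \mid \phi(y) = \phi(y')\}$ has dimension
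    at most $\dim P$.
  \end{lemma}
  \begin{proof}[Proof:]
    We first bound degrees with respect to the very ample class
    $\omega = h+\xi = 4h-\Xi$. Since $P$ is cut out in $\Xi$ by $c-r$ sections of
    $\cO(\xi)$, we have:
    \begin{align*}
      \omega^{n+r-1}\cdot P \le \omega^{N-1}\cdot\Xi \le 4\,\omega^{N-1}h \le 4^N
    \end{align*}
    Use subscripts for classes pulled back from the two factors of $P\times P$. The
    degree of $P\times P$ with respect to $\omega_1+\omega_2$ is at most
    $4^{\dim P}\cdot 16^N \le 64^N$. Now $\Gamma$ is the common zero set of sections
    of $\cO(\xi_1+\xi_2)$, and so also of sections of $\cO(\omega_1+\omega_2)$. By
    B\'ezout's inequality (\cite{Fulton} example 12.3.1) each irreducible component
    of $\Gamma$ has degree at most $64^N$.

    Suppose some component $W$ has dimension at least $n+r$. Its two projections
    $V_1,V_2 \subseteq P$ have the same image $Z$ under $\phi$, and
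    $\dim W \le \dim V_1+\dim V_2-\dim Z$. By symmetry we may assume that $V = V_1$
    has the larger dimension $v$. Then:
    \begin{align}\label{excess}
      2v-\dim Z \ge n+r
    \end{align}
    Moreover, by the projection formula and \eqref{room}:
    \begin{align*}
      \omega^v\cdot V \le \omega_1^v\omega_2^{\dim W-v}\cdot W \le 64^N \le D
    \end{align*}
    Consider the numbers:
    \begin{align*}
      b_i = h^i\xi^{v-i}\cdot V \qquad (0 \le i \le v)
    \end{align*}
    They lie between $0$ and $D$, and they are not all zero because $\omega$ is
    ample.

    On $P$ we have the relation $\sum_j(-1)^jc_j(G)\xi^{r-j} = 0$. For
    $0 \le i \le v-r$ we multiply it by $h^i\xi^{v-r-i}$ and evaluate on $V$. The class
    $h^i\xi^{v-i-j}\cap V$ pushes forward to an effective $j$-dimensional cycle on $X$
    of degree $b_{i+j}$, so lemma \ref{quotient} yields:
    \begin{align*}
      \sum_{j=0}^r(-1)^j\binom{r}{j}b_{i+j} = 0 \qquad (0 \le i \le v-r)
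    \end{align*}
    Thus $b_0,\ldots,b_v$ are the values of a non-zero polynomial in $i$ of degree
    less than $r$.

    However $b_i = 0$ for $0 \le i < v-\dim Z$, since $\xi|_V$ is pulled back from
    $Z$. Likewise $b_i = 0$ for $n < i \le v$, since $h$ is pulled back from $X$. These
    two ranges are disjoint, because the fibres of $\phi$ embed in $X$ and so
    $v-\dim Z \le n$. By \eqref{excess} the polynomial has at least
    $(v-\dim Z)+(v-n) \ge r$ zeros, which is impossible.
  \end{proof}

  Linear recurrences of this kind were used by Jorgenson \cite{Jorgenson} to study
  the duality defect. The opposing lower bound for $\dim\Gamma$ comes from the
  dimension count behind the Ionescu-Wi\'sniewski inequality \cite{Wisniewski}.

  \begin{lemma}\label{uniform}
    For every line $\ell \subset X$ we have $G|_\ell \simeq \cO(1)^r$.
  \end{lemma}
  \begin{proof}[Proof:]
    The bundle $G|_\ell$ is globally generated, of rank $r$ and, by lemma
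    \ref{quotient}, of degree $r$. If it is not $\cO(1)^r$ it has a trivial quotient
    of rank one. This gives a section $\tilde\ell \subset P$ over $\ell$ with
    $h\cdot\tilde\ell = 1$ and $\xi\cdot\tilde\ell = 0$.

    Since $K_X = c_1(\cN)-(N+1)h$ and $c_1(G) = 3c\,h-c_1(\cN)$, we have:
    \begin{align*}
      -K_P = r\xi-K_X-c_1(G) = r\xi+(N+1-3c)h
    \end{align*}
    So $-K_P\cdot\tilde\ell \ge 2$ by \eqref{range}. The dimension of the Hilbert
    scheme of $P$ at $\tilde\ell$ is at least the Euler characteristic of the normal
    bundle of $\tilde\ell$ (see \cite{Kollar} \S II.1), which is:
    \begin{align*}
      -K_P\cdot\tilde\ell+\dim P-3 \ge \dim P-1
    \end{align*}
    Each nearby curve has degree $1$ for $h$ and degree $0$ for $\xi$, so it is the
    product of a line in $X$ and a point of $\PP^M$. Any two distinct points of such a
    curve determine it, and form a pair in $\Gamma$. Hence
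    $\dim\Gamma \ge \dim P+1$, contradicting lemma \ref{semismall}.
  \end{proof}

  To finish we use two published results.
  \begin{itemize}
    \item Andreatta and Wi\'sniewski (\cite{AW} proposition 1.2). Let $Y$ be a
          projective manifold of Picard number one covered by an unsplit family of
          rational curves, such as a family of lines. If a vector bundle has
          splitting type $(b,\ldots,b)$ on every curve of the family, then it is a
          direct sum of copies of one line bundle.
    \item Bertram, Ein and Lazarsfeld (\cite{BEL} proposition 1). If $X$ is defined
          in degree $d$, then $H^i(\PP^N,\cI^m(j)) = 0$ for $i \ge 1$ and
          $j \ge (m+c-1)d-N$.
  \end{itemize}

  \begin{theorem}\label{main}
    Let $X \subset \PP^N$ be a cubic manifold of dimension $n \ge n_0$ and
    codimension $c$. If $n \ge 2c+1$ then $X$ is a complete intersection.
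  \end{theorem}
  \begin{proof}[Proof:]
    We may assume $X$ is not linear. Replacing $\PP^N$ by the linear span of $X$
    preserves the hypotheses, so we may also assume $X$ is non-degenerate.

    Given $x \in X$, choose $c$ cubics which generate $\cI$ near $x$. For a line
    through $x$ to lie on all of them is a system of $3c$ homogeneous equations on
    $\PP^{N-1}$, which has a solution by \eqref{range}. Such a line lies in $X$. Thus
    $X$ is covered by lines, and its Picard group is generated by $\cO(1)$ by the
    Barth-Larsen theorem.

    Lemma \ref{uniform} and the first result quoted above now give
    $G \simeq \cO(1)^r$ (trivially so if $r=0$). Since $H^1(X,\cO(-1)) = 0$ by Kodaira
    vanishing, the sequence \eqref{sequence} splits and:
    \begin{align*}
      \cI/\cI^2 \simeq \cO_X(-2)^r\oplus\cO_X(-3)^{c-r}
    \end{align*}

    By the second result and \eqref{range}, $H^1(\PP^N,\cI^2(j)) = 0$ for $j \ge 2$. So
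    the generators of the summands lift to $r$ quadrics and $c-r$ cubics containing
    $X$. By Nakayama's lemma these $c$ forms generate $\cI$ in a neighbourhood of $X$.
    Any other component of their zero set would thus be disjoint from $X$. But it
    would have dimension at least $n$, and $2n \ge N$. Hence their zero scheme is $X$.
  \end{proof}

  \begin{corollary}
    The cubic manifolds with $n \ge 2c+1$ which are not complete intersections, if
    there are any, form finitely many families.
  \end{corollary}
  \begin{proof}[Proof:]
    They have $n < n_0$, so $N$ is bounded, and so is $\deg X \le 3^c$.
  \end{proof}

  For comparison, here are the principal earlier cases of the conjecture in
  arbitrary codimension:
  \begin{itemize}
    \item Hartshorne \cite{Hartshorne} and Barth and Van de Ven (see
          \cite{BarthICM}) proved it in 1974 when $n$ is large compared with
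          $\deg X$. Bertram, Ein and Lazarsfeld (1991) \cite{BEL} showed that
          $\deg X \le N/2c$ is enough. See \cite{ESS, Park} for later work in this
          direction.
    \item Faltings (1981) \cite{Faltings} proved it for varieties cut out by at most
          $N/2$ equations, and for varieties whose normal bundle splits. The latter
          criterion could replace the last paragraph of the proof of theorem
          \ref{main}. Netsvetaev (1988) \cite{Netsvetaev} allowed more equations.
    \item Landsberg (1996) \cite{Landsberg} treated varieties whose ideal is
          generated by quadrics, for $n$ at least about $3c$, by projective
          differential geometry.
    \item Ionescu and Russo (2013) \cite{IR} proved it for all varieties cut out by
          quadrics, by applying Faltings' criterion to the variety of lines through
          a general point.
  \end{itemize}

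  \begin{remark}
    For equations of degree $d$, the dimension count in lemma \ref{uniform} requires
    $N \ge dc+1$. This is why the argument of this section reaches Hartshorne's range
    only for $d \le 3$, although corollary \ref{numerical} holds for every fixed $d$.
  \end{remark}

\appendix

\section{Integrality in K-theory}\label{appendix}
  This appendix contains the two topological facts used in the proof of proposition
  \ref{key}.

  Recall that $K(\PP^k) = \Z[z]/(z^{k+1})$, where $1+z = \cO(1)$. If
  $\beta \in K(\PP^k)$ has Chern character $\sum_i e^{x_ih}$ with $x_i \in \C$, then
  $\beta = \sum_i(1+z)^{x_i}$ in $K(\PP^k)\otimes\C$. Comparing coefficients gives
  Schwarzenberger's conditions \cite{Schwarzenberger}:
  \begin{align}\label{schwarzenberger}
    \sum_i\binom{x_i}{j} \in \Z \qquad (0 \le j \le k)
  \end{align}
  Holme and Schneider \cite{HS} combined these with the positivity of Segre classes
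  to study varieties of codimension two. We need a consequence of them in which the
  number of roots may be as large as $k$. The argument is a finite analogue of
  P\'olya's theorem on integer-valued entire functions \cite{Polya}.

  \begin{proposition}\label{projective}
    The following holds for all sufficiently large $k$. Let $R$ be an integer with
    $1 \le R \le \sqrt k$, and let $\beta \in K(\PP^k)$ satisfy
    $\ch\beta = \sum_{i=1}^k e^{x_ih}$, where $|x_i| \le R$. Then:
    \begin{align*}
      \beta = \sum_{|l|<2R}m_l\,\cO(l)
    \end{align*}
    for some integers $m_l$ with $|m_l| \le 2^k$.
  \end{proposition}
  \begin{proof}[Proof:]
    For a polynomial $f$ put $T(f) = \sum_i f(x_i)$. By \eqref{schwarzenberger},
    $T(f)$ is an integer whenever $f$ is integer-valued and has degree at most $k$.

    Let $s = \lfloor k/4\rfloor$ and $B = R(k+1)^{2R}$. Since
    $\log B = O(\sqrt k\log k)$, we may assume that:
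    \begin{align}\label{small_B}
      kB < 2^s
    \end{align}
    For integers $0 \le p,q \le k$ we have:
    \begin{align}\label{product}
      \prod_{l=-p}^q(R+|l|) = R\binom{R+p}{R}\binom{R+q}{R}\,p!\,q! \le B\,p!\,q!
    \end{align}
    This bounds $|\prod_{l=-p}^q(x-l)|$ on the disc $|x| \le R$. As every factor in
    \eqref{product} is at least $1$, the bound survives the omission of a factor.

    For $2s < j \le k$ let $f_j(x) = \binom{x+s}{j}$. Its zeros are
    $-s,\ldots,j-s-1$, so on the disc:
    \begin{align*}
      |f_j(x)| \le \frac{B\,s!\,(j-s-1)!}{j!} \le B\binom{j-1}{s}^{-1} \le 2^{-s}B
    \end{align*}
    By \eqref{small_B} the integer $T(f_j)$ is zero. The $f_j$ span the polynomials of
    degree at most $k$ which vanish at $-s,\ldots,s$. It follows that:
    \begin{align}\label{quadrature}
      T(f) = \sum_{l=-s}^s m_lf(l) \mbox{\quad whenever $\deg f \le k$}
    \end{align}
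    where $m_l = T(\Lambda_l)$ and $\Lambda_l$ is the Lagrange polynomial of degree
    $2s$ which is $1$ at $l$ and $0$ at the other integers in $[-s,s]$.

    Since $\Lambda_l$ takes integer values at $2s+1$ consecutive integers, it is
    integer-valued, and $m_l \in \Z$. On the disc, \eqref{product} gives:
    \begin{align*}
      |\Lambda_l(x)| \le \frac{B\,(s!)^2}{(s+l)!\,(s-l)!} \le B
    \end{align*}
    Hence $|m_l| \le kB < 2^k$. If $|l| \ge 2R$ we apply \eqref{quadrature} to
    $\Lambda_l(x)(x/l)^s$, which has degree $3s \le k$. We find
    $|m_l| \le 2^{-s}kB < 1$, so $m_l = 0$. Finally \eqref{quadrature} for the
    polynomials $\binom{x}{j}$, $0 \le j \le k$, says that $\beta = \sum_l m_l(1+z)^l$.
  \end{proof}

  The second fact bounds the denominators in the Chern character of an element of
  high filtration. For $q \ge 0$ define:
  \begin{align*}
    \mu(q) = \prod_{p\ \mathrm{prime}}p^{\lfloor q/(p-1)\rfloor}
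  \end{align*}

  \begin{proposition}\label{adams}
    Let $g : Y \to X$ be a map of finite connected CW complexes which induces
    isomorphisms on $\pi_i$ for $i \le 2k$, where $k \ge 1$. Let $\alpha \in K(X)$
    satisfy $g^*\alpha = 0$. Then:
    \begin{itemize}
      \item $\ch_j(\alpha) = 0$ for $j \le k$
      \item $\mu(j-k)\ch_j(\alpha)$ lies in the image of $H^{2j}(X,\Z)$ in
            $H^{2j}(X,\Q)$ for $j > k$
    \end{itemize}
    Moreover there is an absolute constant $\kappa \ge 1$ such that
    $\mu(q) \le \kappa^qq!$ for all $q$.
  \end{proposition}
  \begin{proof}[Proof:]
    The inclusion of the $2k$-skeleton of $X$ factors through $g$ up to homotopy, so
    $\alpha$ vanishes on this skeleton. Restriction to it is injective on cohomology
    in degrees at most $2k$, which gives the first assertion.

    It also follows that $\alpha$ is pulled back from the quotient of $X$ by its
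    $(2k-1)$-skeleton, a $(2k-1)$-connected complex. Adams' integrality theorem
    \cite{Adams} states that on such a complex $\mu(q)\ch_{k+q}$ of any element of
    K-theory is the image of an integral class. This gives the second assertion.

    Lastly, Mertens' estimate gives:
    \begin{align*}
      \log\mu(q) \le q\sum_{p\le q+1}\frac{\log p}{p-1} = q\log q+O(q)
    \end{align*}
    and $\log q! \ge q\log q-q$.
  \end{proof}

\end{document}
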